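\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{remark}
\newtheorem{para}{\bf}[subsection]
\theoremstyle{plain}
\newtheorem{theorem}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Qp}{{\mathbb Q_p}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bbB}{{\mathbb B}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bh}{{\bf h}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\fru}{{\mathfrak u}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\GL}{{\rm GL}}
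\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\RHom}{R{\rm Hom}}
\newcommand{\Kos}{{\rm Kos}}
\newcommand{\Cas}{{\rm Cas}}
\newcommand{\Dif}{{\rm Dif}}
\newcommand{\JL}{{\rm JL}}
\newcommand{\la}{{\rm la}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\ot}{\otimes}
\newcommand{\vep}{\varepsilon}
\newcommand{\wS}{\widetilde S}
\newcommand{\wH}{\widetilde H}
\newcommand{\wY}{\widetilde Y}

\begin{document}

\title{Translation functors and the Fontaine operator for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a $p$-adic field. We show that Scholze's functor for $\GL_n(K)$ turns translation functors into modifications of $B_{\rm dR}^+$-lattices which move one Hodge--Tate weight at a time. We deduce a classicality theorem along a wall, in every rank. Consider a Galois representation in the completed cohomology of a $p$-adically uniformized unitary Shimura variety. If its Fontaine operator vanishes between two adjacent weights, then the Hecke eigenspace on the definite unitary group has nonzero vectors killed by translation to the corresponding wall. Under standard compatibility assumptions one wall may be prescribed at each embedding of $K$. No finite slope or Taylor--Wiles hypothesis is used.
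\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Qp$ and $G=\GL_n(K)$, $n\ge2$. Jena, Lahiri and Strauch \cite{JLS} carried translation functors over to locally analytic representations. For $\GL_2(\Qp)$ they found that these functors shift the weights of generic trianguline Galois representations. This raises two questions for arbitrary $n$ and $K$. What does translation do on the Galois side? And which property of a Galois representation causes translation to a wall to kill part of the associated representation of $G$? The second question is a form of the classicality problem, since the locally algebraic vectors are those killed by translation to every wall.

\vskip8pt
{\it Walls.} Fix an embedding $\sigma$ of $K$ into the coefficient field $E$, and put $\frg_\sigma={\rm Lie}(G)\ot_{K,\sigma}E$. Let $h_1,\dots,h_n\in E$ be distinct, and ordered so that $h_b-h_a\notin\Z_{>0}$ for $a<b$. They determine a regular infinitesimal character, that of the Verma module $M(\lambda)$ with $\lambda_a=h_a+a-1$. We call $i$ a {\it wall} if $k=h_i-h_{i+1}$ is a positive integer, and we then put
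\[ I_{\sigma,i}={\rm Ann}_{U(\frg_\sigma)}\big(M(\lambda)/M(s_i\cdot\lambda)\big).\]
A module with this infinitesimal character is killed by $I_{\sigma,i}$ exactly when translation to the wall $i$ kills it. If the $h_a$ are integers, it is killed by all $I_{\sigma,i}$ exactly when it is a sum of algebraic representations.

Let $\rho$ be an $n$-dimensional representation of $\Gal_K$ over $E$. Let $D^+$ be the $\sigma$-component of Fontaine's module $D^+_{\rm dif}(\rho)$, with its operators $t$ and $\nabla$ \cite{Fon}. The {\it $\sigma$-weights} of $\rho$ are the eigenvalues of $\nabla$ on $D^+/t$. Suppose they are the $h_a$. We say that $\rho$ is {\it de Rham at $(\sigma,i)$} if
\begin{equation}\label{dR}
\text{there is $e\in D^+/t^{k+1}$, nonzero modulo $t$, with $\nabla e=h_ie$.}
\end{equation}
The generalized $h_i$-eigenspace of $D^+/t^{k+1}$ has rank two, and \eqref{dR} says that the nilpotent part of $\nabla$, the Fontaine operator, vanishes on it. A de Rham representation is de Rham at every wall.

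\vskip8pt
{\it Change of weights.} Let $D$ be the division algebra of invariant $1/n$ over $K$. Scholze's functor $\JL$ \cite{Sch} sends Banach representations of $G$ to complexes of representations of $D^\times\times\Gal_K$. We use a locally analytic version with coefficients in $B_{\rm dR}/B_{\rm dR}^+$. Its cohomology groups $\bbH^j(X)$ carry actions of ${\rm Lie}(D^\times)$, $t$ and $\nabla$. A subrepresentation $\rho\ot W$ in the first nonzero degree of $\JL(\Pi)$ contributes $(D^+[1/t]/D^+)\ot W^\la$ to $\bbH^*(\Pi^\la)$. Let $T_c$ be the translation functor which raises an entry $c$ of the infinitesimal character to $c+1$.

\vskip8pt
{\bf Theorem 1.} (Thm. \ref{change}) {\it If the entry $c$ has multiplicity one, there are natural isomorphisms $\bbH^j(T_cX)\cong T_c\,\bbH^j(X)^{[c]}$. Here $(-)^{[c]}$ is an operation which, on $D^+[1/t]/D^+$, replaces $D^+$ by the sublattice in which the weight $c$ is raised to $c+1$.}

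\vskip8pt
{\it Classicality along a wall.} Let $\wH^j$ be the completed cohomology of a unitary Shimura variety over a CM field $F$ which is uniformized by Drinfeld's space at a place $w$, and put $K=F_w$. Let $\wS$ be the space of $p$-adic automorphic forms on the corresponding definite unitary group; it is a representation of $G$. The set-up is recalled in \ref{setup}. Let $\frp$ be a system of Hecke eigenvalues, and let $\rho:\Gal_F\to\GL_n(E)$ be absolutely irreducible.

\vskip8pt
{\bf Theorem 2.} (Thm. \ref{global}) {\it Suppose that $\rho$ occurs in $\wH^q[\frp]$, where $q$ is the least degree in which this eigenspace is nonzero. If $\rho|_{\Gal_K}$ has distinct $\sigma$-weights and is de Rham at $(\sigma,i)$, then $\wS[\frp]^\la$ has a nonzero vector killed by $I_{\sigma,i}$.}

\vskip8pt
{\bf Theorem 3.} (Thm. \ref{global}) {\it Let $S$ be a set of embeddings at which $\rho|_{\Gal_K}$ has distinct weights. Assume that
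\begin{itemize}
\item[(a)] each $\wH^j[\frp]$ is $\rho$-isotypic (possibly zero);
\item[(b)] $\wS[\frp]^\la$ has a nonzero vector whose infinitesimal character at every $\sigma\in S$ is given by the $\sigma$-weights of $\rho$.
\end{itemize}
For each $\sigma\in S$ let $i_\sigma$ be a wall at which $\rho|_{\Gal_K}$ is de Rham. Then $\wS[\frp]^\la$ has a nonzero vector killed by all $I_{\sigma,i_\sigma}$, $\sigma\in S$.}

\vskip8pt
Assumptions (a) and (b) are the usual compatibilities between $\frp$ and $\rho$. For $n=2$, (a) comes from the congruence relation and \cite{BLR}; see \cite{Liu} for higher rank. For (b) see \cite{DPS}. Theorem 2 needs neither.

If $n=2$, $\rho$ is de Rham and $S$ contains all embeddings, the vectors of Theorem 3 are locally algebraic, so $\frp$ is classical. For $n\ge3$ the theorems fall short of classicality. For de Rham $\rho$ they give vectors for each wall, but not one vector for all walls at the same embedding. We also do not prove the converse implications.

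\vskip8pt
{\it Earlier work.} Pan \cite{PanII} discovered how to obtain classicality from the Fontaine operator on locally analytic vectors, for modular curves. His method was extended by Qiu--Su \cite{QS} and Matsumoto \cite{Mat}, and by Jiang to Hilbert modular forms, first of parallel weight \cite{JiaI} and then of any regular weight \cite{JiaII}. So our conclusion for $n=2$ is essentially known. For $n\ge3$, partially classical vectors have been constructed at points of finite slope, starting from \cite{BHS}. We know of no earlier result of this kind without a slope condition.

For $\GL_2(\Qp)$ the link between translation and change of weights is due to Colmez \cite{Col}, to \cite{JLS}, and in general to Ding \cite{Ding} and Wu \cite{Wu}. Su \cite{Su} studied translation functors on Shimura curves. Our geometric input is the work of Dospinescu and Rodr\'iguez Camargo \cite{DR}. The operator $\Box$ below is the analogue of the operator $u^-$ of Colmez and Dospinescu. Jiang \cite{JiaII} relates Fontaine operators to Vinberg semigroups. Our use of the monoid of matrices is close in spirit, and we claim no priority for this point of view. Section \ref{nonvan} adapts the proof of Casselman's theorem by Beilinson and Bernstein \cite{BB}.

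\vskip8pt
{\it The argument.} If no vectors are killed by translation to a wall, then wall-crossing produces a self-extension of the eigenspace along which the infinitesimal character moves. After applying $\bbH^*$, the Sen operator must move with it. But $\bbH^*$ commutes with wall-crossing in enough weights to show that, under \eqref{dR}, the Sen operator does not move.

\vskip8pt
{\it Notation.} $E/\Qp$ is finite, contains all conjugates of $K$ and splits $D$. For $\tau:K\to E$ we write $\frg_\tau$, $\frg'_\tau$ for the $\tau$-components of the Lie algebras of $G$ and $D^\times$, and $V_\tau$, $V'_\tau$ for their standard representations. The index $\sigma$ is usually dropped. We put $G_0=\GL_n(\cO_K)$, $L=\breve K$, $L_\infty=L(\mu_{p^\infty})$, $\Gamma=\Gal(L_\infty/L)$ and $C=\mathbb C_p$. The generator $\nabla$ of ${\rm Lie}(\Gamma)$ satisfies $\nabla t=t$.

Topological vector spaces are regarded as solid vector spaces, and we use the theory of derived locally analytic vectors of \cite{RR}. Tensor products of Banach and LB spaces are thus completed. A complex of LB spaces is acyclic in the solid sense as soon as it is algebraically acyclic. $X[I]$ is the subspace killed by $I$. Koszul complexes $\Kos(a;X)$ start in degree $0$.

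\section{Translation functors}

\subsection{Elementary translations and wall-crossing}

\begin{para}\label{elem}{\it Elementary translations.}
Let $Z$ be the center of $U(\frg)$ and $z\mapsto z^\vee$ its antipode. For a multiset $\bh=\{h_a\}$ let $\frm_\bh\subset Z$ be the kernel of the infinitesimal character of $M(\lambda)$, $\lambda_a=h_a+a-1$. There is a monic $P\in Z[\theta]$ which is congruent to $\prod_a(\theta-h_a)$ modulo $\frm_\bh$ for all $\bh$. Its coefficients freely generate $Z$. A module is {\it of type $\bh$} if a power of $\frm_\bh$ kills it.

Let $\bh'$ be obtained by replacing one entry $c$ of $\bh$ by $c+1$. As in \cite{JLS}, for $X$ of type $\bh$ and $X'$ of type $\bh'$ put
\[T_cX=\pr_{\bh'}(X\ot V),\qquad T_c^*X'=\pr_{\bh}(X'\ot V^*).\]
These functors are exact and biadjoint, and they preserve admissible locally analytic representations. Let $E_{ab}$ be the matrix units and $\Cas=\sum E_{ab}E_{ba}$. Put $x=\sum E_{ab}\ot E_{ba}$ on $X\ot V$, and $x=-n-\sum E_{ab}\ot E_{ba}$ on $X'\ot V^*$. We have
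\begin{equation}\label{cas}
\Cas_{X\ot V}=\Cas_X+n+2\textstyle\sum E_{ab}\ot E_{ba},
\end{equation}
and likewise for $V^*$. The values of $\Cas$ at $\bh'$ and $\bh$ differ by $2c+n$. Hence $x-c$ is nilpotent on $T_cX$ and on $T_c^*X'$.
\end{para}

\begin{para}{\it Wall-crossing.}
Let $\bh$ be distinct and ordered as in the introduction, and let $i$ be a wall. Put $T=T_{h_i-1}\cdots T_{h_{i+1}}$, let $T^*$ be its adjoint, and put $\Theta=T^*T$. Coevaluation and evaluation induce a unit $\eta:{\rm id}\to\Theta$ and a counit $\vep:\Theta\to{\rm id}$. Write $\overline U=U(\frg)/\frm_\bh$ and $I=I_{\sigma,i}$.
\end{para}

\begin{lemma}\label{wall}
Let $X$ be a $\overline U$-module.
\begin{enumerate}
\item[(i)] $\vep\eta=0$, and $P(h_i)$ acts on $\Theta X$ as a nonzero constant times $\eta\vep$.
\item[(ii)] The sequence $0\to\overline U\to\Theta\overline U\to\overline U\to U(\frg)/I\to0$ is exact.
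\item[(iii)] The conditions $IX=0$, $\vep_X=0$ and $TX=0$ are equivalent, and $\ker\eta_X=X[I]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[3.5]{BG}, natural transformations between projective functors on $\overline U$-modules are determined by their values on $M(\lambda)$. The module $\Theta M(\lambda)$ is projective with Verma factors $M(\lambda)$ and $M(s_i\cdot\lambda)$, so it is the projective cover of $L(s_i\cdot\lambda)$. The maps $\eta$ and $\vep$ are nonzero and lie in one-dimensional spaces. So $\eta$ is injective, and $\vep$ has kernel ${\rm im}\,\eta$ and image $M(s_i\cdot\lambda)$. In particular $\eta\vep$ spans the radical of the two-dimensional algebra ${\rm End}(\Theta M(\lambda))$.

This projective cover is parabolically induced from the big projective module of the $\mathfrak{gl}_2$ attached to $s_i$. On the latter the Casimir element is not diagonalizable \cite[3.12]{Hum}. Through the Harish-Chandra homomorphism, $P(h_i)$ acts as a nonzero multiple of its nilpotent part, since the $h_a$ are distinct. This proves (i).

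The functor $-\ot_{\overline U}M(\lambda)$ is an exact, fully faithful functor on Harish-Chandra bimodules \cite[5.9]{BG}. This gives (ii), and shows that ${\rm im}\,\vep_X=IX$. The rest of (iii) follows because $T\vep$ is surjective and $T\eta$ is injective, by adjunction.
\end{proof}

For a complex $X$ of $\overline U$-modules let $\cR(X)$ be the total complex of $X\xrightarrow{\eta}\Theta X\xrightarrow{\vep}X$, with the first term in degree $0$.

\subsection{Admissible representations}
Put $U^\sigma=\bigotimes_{\tau\ne\sigma}U(\frg_\tau)$. Let $I^\sigma\subset U^\sigma$ be a two-sided ideal. We compute $\RHom_{U^\sigma}(U^\sigma/I^\sigma,X)$ using an equivariant resolution by modules $U^\sigma\ot R$, with $R$ an algebraic representation. It is then a complex of $G$-representations with terms $X\ot R^*$. Let $z=(z_1,\dots,z_n)$ be the generators of $\frm_\bh$ given by the coefficients of $P$.

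\begin{lemma}\label{inj}
Let $\Pi$ be a locally analytic representation of $G$ which, over $G_0$, is a direct summand of some $C^\la(G_0,E)^m$. Put $\Pi_1=\Pi[I^\sigma]$. Then
\[\RHom_{U^\sigma}(U^\sigma/I^\sigma,\Pi)\simeq\Pi_1,\quad \Kos(z;\Pi_1)\simeq\Pi_1[\frm_\bh],\quad \cR(\Pi_1[\frm_\bh])\simeq\Pi_1[I].\]
\end{lemma}

\begin{proof}
Dualize and pass to the Banach algebras $D_r$ of \cite{ST}. For a cofinal set of radii, $D_r$ is finite free over a $p$-adic completion of the enveloping algebra \cite[\S10]{AW}. It is therefore flat over $U^\sigma\ot U(\frg)$. Since $U(\frg)$ is free over $Z$, this gives the first two claims. It also shows that the dual of $\Pi_1[\frm_\bh]$ is, at each such radius, flat over the quotient of $U(\frg)$ by the contragredient character. The dual of $\cR$ is the corresponding complex for that character, by \cite[3.5]{BG}. The last claim now follows from \ref{wall} (ii) and (iii).
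\end{proof}

\begin{lemma}\label{koszul}
Let $a=(a_1,\dots,a_r)$ be commuting endomorphisms of an admissible Banach or locally analytic representation $\Pi$. If $\Pi[a]=0$, then $\Kos(a;\Pi)$ is acyclic. In the Banach case, an ideal of an algebra of endomorphisms commuting with $a$ acts nilpotently on $H^*\Kos(a;\Pi)$ if it kills $\Pi[a]$.
\end{lemma}

\begin{proof}
The dual $M$ is finitely generated over a noetherian ring: the Iwasawa algebra, or $D_r$ after flat base change. The Koszul homology of $M$ is killed by $(a)$. By the Artin--Rees lemma for central variables it is a subquotient of a finite sum of copies of $M/(a)^NM$, for some $N$. The latter is filtered by quotients of sums of copies of $M/(a)M$.
\end{proof}

\section{Locally analytic periods of the Lubin--Tate tower}

\subsection{The period ring}

\begin{para}{\it The tower.}
Let $\cM$ be the Lubin--Tate space of infinite level over $L$ \cite{SW}. It is a $G$-torsor over $\bbP=\bbP^{n-1}_L$ and a $D^\times$-torsor over Drinfeld's space $\Omega$. The map $\cM/G_0\to\bbP$ has local sections \cite{GH}. So we can fix a finite cover of $\bbP$ by rational affinoids such that every intersection $Y$ lies in a torus in an affine chart and lifts to $\cM/G_0$, and such that the preimage $\wY\subset\cM$ of the lift is affinoid perfectoid. The preimage of $Y$ in $\cM$ is $\coprod_{h\in G/G_0}h\wY$. Fix a compact open $H\subset D^\times$ stabilizing all $\wY$.

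The comparison between the Tate module and the Dieudonn\'e module gives maps
\[g_\tau:V_\tau\ot\bbB_{\rm dR}^+\longrightarrow V'_\tau\ot\bbB_{\rm dR}^+ ,\]
where period rings are tensored with $E$ over $(K,\sigma)$. These maps are equivariant for $G\times D^\times\times\Gal_L$. For $\tau\ne\sigma$ they are invertible. The determinant of $g=g_\sigma$ is $\nu t$ with a unit $\nu$. The reduction $\bar g$ modulo $t$ has rank $n-1$. Its image defines the map to $\bbP$, and its kernel $\ell$ defines the map to $\Omega$. On matrix entries, equivariance reads
\begin{equation}\label{equiv}
\xi(g_\tau)=g_\tau\xi,\qquad \xi'(g_\tau)=-\xi'g_\tau,\qquad\nabla(g_\tau)=0\qquad(\xi\in\frg_\tau,\ \xi'\in\frg'_\tau),
\end{equation}
and the components at other embeddings kill $g_\tau$. Thus $\xi(\nu)=\tr(\xi)\nu$ for $\xi\in\frg$, and $\nabla\nu=-\nu$.
\end{para}

We use the following results of \cite{DR}, applied to both towers.

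\begin{theorem}[Dospinescu--Rodr\'iguez Camargo]\label{DR}
\hfill
\begin{enumerate}
\item[(i)] The derived locally analytic vectors of $\widehat\cO(\wY_C)$ for $G_0$, for $H$ and for $G_0\times H$ agree, and are concentrated in degree $0$. Call this ring $A_C$.
\item[(ii)] The nilradical $\frn_\ell=\Hom(V/\ell,\ell)\subset A_C\ot\frg$ of the stabilizer of $\ell$ kills $A_C$.
\item[(iii)] $A_C$ has an arithmetic Sen operator. That is, it is a union of spaces $C\ot_{L_m}A_m$, with $L_m\subset L_\infty$ finite over $L$ and $A_m$ a Banach space on which $\Gal(L_\infty/L_m)$ acts analytically. The linear extension of $\nabla$ is given by a central section of the Levi quotient of the stabilizer of $\ell$.
\end{enumerate}
\end{theorem}

\begin{para}{\it The ring $\bbB$.}
Take the derived $\Gal_{L_\infty}$-invariants of $\bbB^+_{\rm dR}(\wY_C)/t^N$, and then the derived locally analytic vectors for $G_0\times H\times\Gamma$. Call the result $\bbB_N$. By (i), (iii) and Tate's computation of the cohomology of $C$, the complex $A=\bbB_1$ lies in degree $0$, and it becomes $A_C$ after extending scalars from $L_\infty\ot_{K,\sigma}E$ to $C$. By d\'evissage all $\bbB_N$ lie in degree $0$, and $G_0$ may be omitted in their definition. The ring $\bbB=\varprojlim\bbB_N$ is $t$-torsion free, $\bbB/t^N=\bbB_N$, and $\bbB$ contains the entries of the $g_\tau$.

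Evaluating on $\bar g$ and $\nu$ shows that the central section in (iii) is minus the projector onto $\ell$. Together with (ii) this gives:
\begin{equation}\label{sen}
\xi+\tr(\xi)\nabla\ \text{ kills $A$ for every }\xi\in\Hom(V\ot A,\ell).
\end{equation}
\end{para}

\subsection{Coordinates and derivations}
Trivialize ${\rm im}\,\bar g$ over $Y$, so that $\bar g$ becomes a matrix of size $(n-1)\times n$. Let $y=(y_1,\dots,y_d)$ consist of its entries, of $\nu$, and of the entries of the $g_\tau$ for $\tau\ne\sigma$, all taken modulo $t$.

\begin{lemma}\label{taylor}
$A_C=\varinjlim\cO(Y')\langle p^{-m}(y-y')\rangle$. The limit runs over all $m$, all covers $Y'$ of $Y_C$ of finite level, and all $y'\in\cO(Y')^d$ with $|y-y'|<|p|^m$.
\end{lemma}

\begin{proof}
We follow \cite[\S4]{BC} and \cite[\S4.3]{PanI}. By \eqref{equiv} the map $A_C\ot{\rm Lie}(G)\to A_C^d$, $\xi\mapsto\xi(y)$, is onto with kernel $\frn_\ell$. By \ref{DR} (ii) it yields commuting derivations $\partial/\partial y_j$, whose common kernel consists of the smooth vectors. For $f\in A_C$ the elements $\partial^\alpha f/\alpha!$ grow at most geometrically, in the analytic norm of some open subgroup. Smooth vectors are dense in $\widehat\cO(\wY_C)$, so we can choose $y'$ with $m$ large. After shrinking the subgroup, $y-y'$ has analytic norm less than $|p|^m$. Then
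\[f_\alpha=\sum_\beta(y'-y)^\beta\,\frac{\partial^{\alpha+\beta}f}{\alpha!\,\beta!}\]
converges to a smooth vector, and $f=\sum f_\alpha(y-y')^\alpha$. The same formula recovers the coefficients of any such series, which gives injectivity.
\end{proof}

\begin{prop}\label{weyl}
There are derivations $\partial_{ab}$ of $\bbB$ which commute with each other and with $\nabla$, and which satisfy $\partial_{ab}(g_{cd})=\delta_{ac}\delta_{bd}$. The matrix units of $\frg$ and $\frg'$ act as
\begin{equation}\label{EE}
E_{ab}=\sum_cg_{ca}\partial_{cb}-\delta_{ab}\nabla,\qquad E'_{ab}=-\sum_cg_{bc}\partial_{ac}+\delta_{ab}\nabla .
\end{equation}
For $\tau\ne\sigma$ the same holds for $g_\tau$, without the terms $\nabla$.
\end{prop}

\begin{proof}
On $\bbB[1/t]$ the operators $E_{ab}+\delta_{ab}\nabla$ define an action of $\frg$. It is compatible with the action of left invariant vector fields on the functions $g_{ab}$. So it extends to an action of the ring of differential operators on $\GL_n$, with
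\[\partial_{cb}=(\nu t)^{-1}\sum_a{\rm adj}(g)_{ac}\,(E_{ab}+\delta_{ab}\nabla).\]
The adjugate matrix has image in $\ell$ modulo $t$. By \eqref{sen}, $\partial_{cb}$ therefore preserves $\bbB$. For $\tau\ne\sigma$ the matrix $g_\tau$ is invertible and there is nothing to check.

The difference of the two sides of the formula for $E'_{ab}$ is a continuous derivation $\Delta$, linear over $L_\infty\ot E$, which kills $t$ and all entries of all $g_\tau$. Suppose $\Delta\bbB\subset t^j\bbB$. Then $t^{-j}\Delta$ induces a derivation of $A$, hence of $A_C$. It kills the minors of $\bar g$, hence the coordinates on $\bbP$, hence all $\cO(Y')$. It also kills $y$. By \ref{taylor} it is zero. So $\Delta\bbB\subset t^{j+1}\bbB$, and $\Delta=0$ by induction.
\end{proof}

We identify the centers of $U(\frg)$ and $U(\frg')$, and mark the action through $\frg'$ by a prime. Left and right invariant differential operators on $\GL_n$ have the same center, up to the antipode. So \eqref{EE} shows that $z^\vee=z'$ on $\bbB$ for $z\in Z$. Capelli's identity says that $\det(g)\det(\partial)$ is the central element with eigenvalue $\prod_a(\mu_a+n-a)$ on the highest weight $\mu$, for the action by the $\sum_cg_{ca}\partial_{cb}$. By \eqref{EE} this reads
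\begin{equation}\label{capelli}
\det(g)\det(\partial)=P'(\nabla).
\end{equation}
Hence $\Box=t^{-1}P'(\nabla)$ preserves $\bbB$. It commutes with $G$ and $D^\times$.

\subsection{The functor $J$}

\begin{para}\label{defJ}{\it Definition.}
Put $\bbB^-=\bbB[1/t]/\bbB$. Let $X$ be a bounded below complex of locally analytic representations of $G$. Let $\cC(X)$ be the \v Cech complex of our cover with terms $\prod_{h\in G/G_0}\bbB^-(h\wY)\ot X$. These terms do not depend on the lift of $Y$. The group $G\times G$ acts on $\cC(X)$ through the two factors. Using the diagonal action we put
\[J(X)=R\Gamma(G,\cC(X)),\qquad\bbH^j(X)=H^j(J(X)).\]
By Shapiro's lemma, $J(X)$ is built from the finitely many complexes $R\Gamma(G_0,\bbB^-(\wY)\ot X)$. So every element of $\bbH^j(X)$ is killed by a power of $t$. If $D(-)$ denotes the distribution algebra, we also have
\begin{equation}\label{bimod}
J(X)=\RHom_{D(G\times G)}(D(G),\cC(X)).
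\end{equation}
The central element $z^\vee\ot1-1\ot z$ kills $D(G)$. So $z$ acting on $X$ and $z^\vee$ acting on $\bbB^-$ induce the same map on $\bbH^j(X)$. We conclude that {\it $Z$ acts on $\bbH^j(X)$ through $X$ in the same way as through $\frg'$.} Moreover
\begin{equation}\label{box}
t\,\Box=P(\nabla),\qquad\Box\,t=P(\nabla+1)\qquad\text{on }\bbH^j(X).
\end{equation}
If $X$ is of type $\bh$, it follows that $\bbH^j(X)$ is the direct sum of the generalized eigenspaces $\bbH^j(X)_w$ of $\nabla$. We call $w$ the {\it weight}.
\end{para}

For a complex $\cY$ of locally analytic $H$-representations with commuting Galois action, put
\[\Dif(\cY)=R\Gamma\big(\Gal_{L_\infty},\,(B_{\rm dR}/B_{\rm dR}^+)\ot_{K,\sigma}\cY\big)^{R\Gamma\text{-}\la}.\]
If $\cY$ has no cohomology below degree $m$, neither has $\Dif(\cY)$. In that case a closed subrepresentation $\rho\ot W_0\subset H^m(\cY)$ gives an injection
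\begin{equation}\label{embed}
(D^+[1/t]/D^+)\ot_EW_0\hookrightarrow H^m(\Dif(\cY)).
\end{equation}

\begin{prop}\label{compare}
For a bounded complex $\Pi$ of admissible unitary Banach representations of $G$, there is a natural isomorphism $J(\Pi^\la)\cong\Dif(\JL(\Pi)^\la)$.
\end{prop}

\begin{proof}
This is the argument used in \cite{DR} to compare $\JL$ with its locally analytic version. We pass to the limit in Scholze's primitive comparison theorem \cite[Thm. 3.2]{Sch}. It shows that $(B_{\rm dR}^+/t^N)\ot\JL(\Pi)$ is the \v Cech complex with terms $R\Gamma(G_0,\bbB_{\rm dR}^+(\wY_C)/t^N\ot\Pi)$. Take derived $\Gal_{L_\infty}$-invariants and derived $H\times\Gamma$-analytic vectors. These operations commute with $R\Gamma(G_0,-\ot\Pi)$, and turn the period ring into $\bbB_N$. Since $\bbB_N$ is locally analytic for $G_0$, the projection formula \cite{RR} allows us to replace $\Pi$ by its derived locally analytic vectors. These are $\Pi^\la$, by admissibility. Now multiply by $t^{-N}$ and let $N$ grow.
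\end{proof}

\begin{lemma}\label{other}
For a two-sided ideal $I^\sigma\subset U^\sigma$ we have
\[J\big(\RHom_{U^\sigma}(U^\sigma/I^\sigma,X)\big)\cong\RHom_{U^\sigma}\big(U^\sigma/I^\sigma,J(X)\big),\]
where on the right $U^\sigma$ acts through the $\frg'_\tau$.
\end{lemma}

\begin{proof}
Write $I_1=I^\sigma$. It is stable under the adjoint group, so $I_1D(G)=D(G)I_1$. By the flatness used in \ref{inj} and by \eqref{bimod}, the left side is $\RHom_{D(G\times G)}(D(G)/I_1D(G),\cC(X))$. Resolving this quotient from the other side, we may replace $\RHom(U^\sigma/I_1,X)$ by $\RHom(U^\sigma/I_1^\vee,\bbB^-)$, formed with the $\frg_\tau$.

By \ref{weyl}, $\bbB^-$ is a module over the ring $\cD$ of differential operators on $\prod_{\tau\ne\sigma}\GL_n$, compatibly with $G\times H$. The algebras $\frg_\tau$ and $\frg'_\tau$ act by the left and right invariant vector fields. The ring $\cD$ is free over both enveloping algebras. Again by stability under the adjoint group, $I_1^\vee$ in the first and $I_1$ in the second generate the same left ideal $\mathcal I\subset\cD$. So both $\RHom(U^\sigma/I_1^\vee,\bbB^-)$ for the $\frg_\tau$ and $\RHom(U^\sigma/I_1,\bbB^-)$ for the $\frg_\tau'$ are equivariantly isomorphic to $\RHom_\cD(\cD/\mathcal I,\bbB^-)$.
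\end{proof}

\section{Translation functors and Scholze's functor}

\subsection{Change of weights}
Let $M=\bigoplus M_w$ be a module with operators $t$ and $\nabla$. Define $M^{[c]}$ by replacing $M_c$ with a copy of $M_{c-1}$. The operator $t$ maps $M_{c-1}$ identically onto this copy, and maps the copy to $M_{c+1}$ by the old $t^2$. Suppose $M=D^+[1/t]/D^+$ and $c$ is a weight of multiplicity one. Then $M^{[c]}=D^+[1/t]/D_1^+$, where $D_1^+$ is the kernel of $D^+\to(D^+/t)_c$.

\begin{theorem}\label{change}
Let $X$ be of type $\bh$ and $X'$ of type $\bh'$, as in \ref{elem}.
\begin{enumerate}
\item[(i)] There are natural maps
\[\gamma:\bbH^j(T_cX)\to T_c\bbH^j(X),\qquad\gamma^*:T_c^*\bbH^j(X')\to\bbH^j(T_c^*X')\]
which commute with $\frg'$, $t$ and $\nabla$, and which are bijective in every weight other than $c$.
\item[(ii)] On $T_c^*\bbH^j(T_cX)$ we have $\bbH^j(\vep)\circ\gamma^*=\vep\circ T_c^*\gamma$, where $\vep$ is the counit of $T_c^*T_c$.
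\item[(iii)] If $c$ has multiplicity one in $\bh$, then $\bbH^j(T_cX)\cong T_c\bbH^j(X)^{[c]}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Let $v_a$, $v'_a$ be the standard bases. Define maps between $\bbB^-\ot V$ and $\bbB^-\ot V'$ by
\[\gamma(f\ot v_b)=\sum_ag_{ab}f\ot v'_a,\qquad\delta(f\ot v'_a)=\sum_b\partial_{ab}f\ot v_b .\]
Let $x_\bbB$ be the operator $x$ on $\bbB^-\ot V$, and $x'$ the one on $\bbB^-\ot V'$. Then \eqref{EE} gives
\[\gamma\delta=\nabla-x',\qquad\delta\gamma=\nabla+n+x_\bbB .\]
These identities also hold over $\bbB$, where $\gamma$ is injective and equivariant. So $\delta$ is equivariant too. We obtain maps between $\bbH^j(X\ot V)$ and $\bbH^j(X)\ot V'$.

On $\bbH^j(X\ot V)$ we have $\Cas_\bbB=\Cas_{X\ot V}$ and $\Cas_{\bbB\ot V}=\Cas_X$, by the argument after \eqref{bimod}. By \eqref{cas} this gives $x_\bbB+x+n=0$, where $x$ is the operator on $X\ot V$. Thus
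\begin{equation}\label{mf}
\gamma\delta=\nabla-x',\qquad\delta\gamma=\nabla-x .
\end{equation}
Both maps commute with $\frg'$. By \ref{defJ} they therefore respect the summands defining $T_c$. On these summands $x-c$ and $x'-c$ are nilpotent. So both composites in \eqref{mf} are bijective in weights other than $c$.

For $\gamma^*$ use the transposed maps between $\bbB^-\ot V'^*$ and $\bbB^-\ot V^*$. The same computation gives $\delta^*\gamma^*=\nabla-x'$ and $\gamma^*\delta^*=\nabla-x$, with $x$ normalized on $V^*$ as in \ref{elem}.

(ii) Both counits are induced by evaluation, and $\langle v,g^*v'^*\rangle=\langle gv,v'^*\rangle$.

(iii) Here $c\notin\bh'$. By \eqref{box}, $t:\bbH^j(T_cX)_{c-1}\to\bbH^j(T_cX)_c$ is bijective. Now apply (i).
\end{proof}

\subsection{The Fontaine operator and wall-crossing}
Let $i$ be a wall of $\bh$, and put $k=h_i-h_{i+1}$ and $w=h_{i+1}-1$.

\begin{theorem}\label{local}
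Let $X$ be a bounded complex of admissible locally analytic representations killed by $\frm_\bh$, and suppose $\bbH^{m-1}(X)=0$. Suppose that $\bbH^m(X)$ has a nonzero $\frg'$-submodule $W$ on which $\nabla=w$, $t^{k+1}=0$, and $t^k$ is injective. Then $\cR(X)$ is not acyclic.
\end{theorem}

\begin{proof}
Suppose it is acyclic. Then $X\xrightarrow{\eta}\Theta X\xrightarrow{\vep}X$ is an exact triangle. As $\bbH^{m-1}(X)=0$, the map $\eta:\bbH^m(X)\to\bbH^m(\Theta X)$ is injective. Iterating \ref{change} gives maps
\[\Theta\,\bbH^m(X)\xleftarrow{\ \gamma\ }T^*\bbH^m(TX)\xrightarrow{\ \gamma^*\ }\bbH^m(\Theta X).\]
They are compatible with the counits, and bijective in all weights outside $\{h_{i+1},\dots,h_i-1\}$. In particular they are bijective in the weights $w$ and $w+k+1=h_i$.

Let $b\in\Theta W$. Write $b=\gamma(b_1)$ with $b_1$ of weight $w$, and put $b_2=\gamma^*(b_1)$. By injectivity of $\gamma$ in these two weights, $\nabla b_2=wb_2$ and $t^{k+1}b_2=0$. So $t^kb_2$ is killed by $t$, and is an eigenvector of $\nabla$ with eigenvalue $h_i-1$. By \eqref{box},
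\[P(h_i)\,t^kb_2=\Box\,t\,(t^kb_2)=0 .\]
By \ref{wall} (i) this says that $\eta\vep(t^kb_2)=0$. Since $\eta$ is injective, $t^k\vep(b)=\vep(t^kb_2)=0$. But $\vep(b)\in W$, so $\vep(b)=0$. Thus the counit of $W$ vanishes, and $TW=0$ by \ref{wall} (iii).

On the other hand, $\eta$ embeds $W$ into $\bbH^m(\Theta X)_w\cong T^*\bbH^m(TX)_w$. By adjunction, a module killed by $T$ has no nonzero map to a module of the form $T^*(-)$. So $W=0$, a contradiction.
\end{proof}

\section{A non-vanishing result}\label{nonvan}
This section is needed only for Theorem 3. We extend scalars along an embedding $E\to C$ over $K$. A {\it test ring} is an affinoid perfectoid $C$-algebra. If a complex of the form $C^\bullet(\frn,X\ot R)$ is acyclic for test rings $R$, it is also acyclic for sousperfectoid $R$, since such a ring is a module direct summand of a test ring.

\subsection{Statement and fibres}

\begin{prop}\label{cons}
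Let $X$ be a bounded complex of admissible locally analytic representations of type $\bh$, where $\bh$ has distinct entries. If $J(X)=0$, then $X$ is acyclic.
\end{prop}

For the rest of the section, $X$ is as in \ref{cons} and $J(X)=0$.

\begin{lemma}\label{fibre}
$C^\bullet(\frn_\ell,X\ot R)$ is acyclic for every test ring $R$ and every $\ell\in\Omega(R)$.
\end{lemma}

\begin{proof}
For a vector bundle $\cE$ on $\bbP_C$, define $J_\cE$ like $J(X)$, with $\bbB^-$ replaced by $(A_C\ot_\cO\cE)\ot_CR$. Taking the fibre of $t$ on $J(X)$ and extending scalars gives $J_\cO=0$.

We first show that $J_\cE$ is acyclic for all $\cE$. By \eqref{EE} the nilradical $\frn'$ of the stabilizer of ${\rm im}\,\bar g$ kills $A_C$. So each term of the \v Cech complex $J_\cO$ is a module over $(\cO\ot U(\frg'))/\frn'$ on an affine Zariski open set containing $Y$. The direct images of the associated sheaves form a cohomologically bounded complex $\cG$ of quasi-coherent modules on the scheme $\bbP_C$, with $R\Gamma(\cG\ot\cE)=J_\cE$. By \ref{defJ} its cohomology sheaves are of type $\bh$. Induce $\cG$ to the full flag variety. The direct image of the result on $\bbP_C$ is the base change of $\cG$ from the center of the Levi enveloping algebra to that of the Cartan subalgebra, so it is a finite sum of copies of $\cG$. For a regular infinitesimal character, $R\Gamma$ on the flag variety is conservative \cite{BB}. Hence $\cG=0$, and all $J_\cE$ are acyclic.

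Suppose first that $\ell$ lifts to a point $\tilde\ell\in\cM(R)$, with image $\pi\in\bbP(R)$. Let $R_Y$ be the ring of functions on $\pi^{-1}(Y)$. Resolve the graph of $\pi$ by Beilinson's resolution of the diagonal. Since $A_C$ is flat over $\cO(Y_C)$ by \ref{taylor}, we find that the version of $J(X)$ with coefficients $A_C\ot_{\cO(Y_C)}R_Y$ is acyclic.

We compute these coefficients. After decomposing $R_Y$ and translating by $G$, we may assume that $\tilde\ell$ lands in $\wY$. Evaluation along the orbit of $\tilde\ell$ gives a map
\[A_C\ot_{\cO(Y_C)}R_Y\longrightarrow C^\la(G_0,R_Y)^{\frn_\ell},\]
where $\frn_\ell$ acts on the side which commutes with $G_0$. The proof of \ref{taylor} applies also to the target, with the same coordinates $y$ and with locally constant functions in place of $\cO(Y')$. So the map is an isomorphism. By the Poincar\'e lemma the target is $C^\bullet(\frn_\ell,C^\la(G_0,R_Y))$. Tensoring with $X$ and taking $G_0$-cohomology therefore gives $C^\bullet(\frn_\ell,X\ot R_Y)$, compatibly with restriction in $Y$. Tate acyclicity now proves the lemma for such $\ell$.

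In general $\ell$ lifts over a pro-finite \'etale $\cO_D^\times$-torsor $R\to R'$. We conclude by applying $R\Gamma(\cO_D^\times,-)$, which sends $R'$ to $R$.
\end{proof}

\subsection{Crossing the boundary of Drinfeld's space}
Let $\Phi=(\Phi_1\subset\dots\subset\Phi_n)$ be a full flag in $V\ot R$ with an adapted basis. Let $\frn_\Phi$ be the nilradical of its stabilizer. Say that $\Phi$ is {\it $m$-generic} if at no point of $R$ is $\Phi_m$ contained in a $K$-rational hyperplane.

\begin{lemma}\label{flags}
If $\Phi$ is $m$-generic for some $m$, then $C^\bullet(\frn_\Phi,X\ot R)$ is acyclic.
\end{lemma}

\begin{proof}
For $m=1$ this follows from \ref{fibre}, since $\frn_{\Phi_1}$ is an ideal in $\frn_\Phi$. Assume the lemma for $m$, and let $\Phi$ be $(m+1)$-generic. Let $\fru$ be the nilradical of the parabolic obtained by forgetting $\Phi_m$, and let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple of its Levi factor. The flags which differ from $\Phi$ only in $\Phi_m$ are parametrized by $\zeta\in\bbP^1_R$. Their nilradicals are spanned by $\fru$ and $e_\zeta=f+\zeta h-\zeta^2e$, or by $\fru$ and $e$ if $\zeta=\infty$. It suffices to show that $C^\bullet(\fru,X\ot R)$ is acyclic.

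If it is not, let $j$ be the least degree in which it has cohomology after some rational localization, and replace $R$ by such a localization. For a Banach $R$-module $B$ put $Q(B)=H^j(\fru,X\ot B)$. Let $v\in Q(R)$. By Tate acyclicity and the choice of $j$, it is enough to show that $v$ vanishes near each point of the Berkovich spectrum of $R$.

{\it Localizing.} The pairs (point of $R$, $\zeta$) at which the flag is not $m$-generic form a closed set. This is because the rational hyperplanes form a profinite set. As $\Phi$ is $(m+1)$-generic, the fibre of this bad set over the chosen point is a compact set of rational points of $\bbP^1$. After a constant change of basis it does not contain $\infty$.

Represent $v$ by a cocycle in a $\frg$-stable Banach subcomplex. Choose $r\in|C^\times|$ larger than the norm of $e$ on this subcomplex; the bound persists under localization. After localizing $R$ near the point, the bad set lies in finitely many open discs $|\zeta-c_l|<\epsilon$, with $c_l\in R$ and $r\epsilon<|p|^{1/(p-1)}$. We may assume that there is at least one disc, and that the closed discs $\Delta_l$ of radius $\epsilon$ are disjoint. Let $\Delta_\infty$ be the complement of the open discs, and put $\Sigma_l=\Delta_\infty\cap\Delta_l$. By induction $e$ is bijective on $Q(B)$ for all sousperfectoid $R$-algebras $B$. Likewise $(\zeta-c_1)^{-2}e_\zeta$ is bijective on $Q(B)$ for all sousperfectoid $\cO(\Delta_\infty)$-algebras $B$.

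{\it A Weyl algebra.} Adjoin to $Q$ a root $\mu$ of $\mu^2+2\mu=h^2+2h+4fe$; this replaces $Q$ by two copies of itself. Put $u=\frac12(\mu-h)e^{-1}$. Then $[e,u]=1$, $h=\mu-2ue$ and $f=\mu u-u^2e$. With $\omega=u+\zeta$ we get
\[e_\zeta=\omega(\mu-\omega e)=(\mu+2-e\omega)\,\omega .\]
Hence $\omega$ is bijective on $Q(\cO(\Sigma_l))$. It is also bijective as a map from $Q(\cO(\Delta_\infty)_0)$ to $Q(\cO(\Delta_\infty))$, where the index $0$ means vanishing at $\infty$. The Mittag-Leffler sequence
\[0\to R\to\cO(\Delta_\infty)\oplus\bigoplus_l\cO(\Delta_l)\to\bigoplus_l\cO(\Sigma_l)\to0\]
is split. Its last map becomes an isomorphism when $\cO(\Delta_\infty)$ is replaced by $\cO(\Delta_\infty)_0$. Apply $Q$ to both sequences, and map the second to the first by $\omega$. The snake lemma gives
\[Q(R)\cong\bigoplus_lQ(\cO(\Delta_l))/\omega ,\]
and $e$ on the left corresponds to $e-\partial_\zeta$ on the right.

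{\it Conclusion.} The same holds with $R$ replaced by the ring of functions on the disc $|a|\le r$ over $R$, or on the circle $|a|=r$. There, multiplication by $\exp(a(\zeta-c_l))$ conjugates $e-\partial_\zeta$ into $e-\partial_\zeta+a$. So $e+a$ is bijective on $Q$ of the disc and on $Q$ of the circle. On the circle, $(e+a)^{-1}v=\sum_{s\ge0}(-e)^sv\,a^{-s-1}$, by the choice of $r$. This element extends to the disc, so its coefficient of $a^{-1}$ is zero. That coefficient is $v$.
\end{proof}

\begin{proof}[Proof of \ref{cons}]
Every flag is $n$-generic. So the complex computing the homology of the universal nilradical with coefficients in $X\ot\cO$ is acyclic on small affinoids of the flag variety. Its hypercohomology therefore vanishes. The cohomology of the enhanced sheaf of differential operators on the flag variety is $U(\frg)\ot_ZU(\mathfrak t)$, with $\mathfrak t$ the Cartan subalgebra \cite{BB}. Hence this hypercohomology is $(X\ot C)\ot_ZU(\mathfrak t)$, a sum of $n!$ copies of $X\ot C$.
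\end{proof}

\section{Hecke eigenspaces in completed cohomology}

\subsection{The global setting}

\begin{para}\label{setup}{\it Uniformized Shimura varieties.}
Let $F$ be a CM field containing an imaginary quadratic field in which $p$ splits. Let $w\mid p$ and $K=F_w$. Let ${\bf G}'$ be a unitary similitude group over $\mathbb Q$ of the kind considered in \cite[6.50]{RZ} and \cite{Var}. It has signature $(1,n-1)$ at one real place, it is definite at the others, and its factor at $w$ is $D^\times$. Let $\bf G$ be the inner form which is definite at all real places, has factor $G$ at $w$, and agrees with ${\bf G}'$ elsewhere. Fix a sufficiently small level $\mathcal K^w$ away from $w$, and put
\[\wS=C\big({\bf G}(\mathbb Q)\backslash{\bf G}(\mathbb A_f)/\mathcal K^w,E\big).\]
This is an admissible unitary Banach representation of $G$. Over $G_0$ it is a direct summand of some $C(G_0,E)^m$.

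Let $R\widetilde\Gamma$ be the cohomology complex of the Shimura variety of ${\bf G}'$ of level $\mathcal K^w$, completed at $w$. Its cohomology groups $\wH^j$ are admissible representations of $D^\times$ with an action of $\Gal_F$. We use $p$-adic uniformization (loc. cit.) in the form of a Hecke equivariant isomorphism
\begin{equation}\label{unif}
R\widetilde\Gamma\cong\JL(\wS)
\end{equation}
of complexes of $D^\times\times\Gal_L$-representations. See \cite[\S6]{Sch} for $n=2$ and \cite{Liu} in general. Let $\frp$ be a maximal ideal, with residue field $E$, of the algebra generated over $E$ by the spherical Hecke operators at good places.
\end{para}

\subsection{Classicality along a wall}

\begin{theorem}\label{global}
Theorems 2 and 3 of the introduction hold.
\end{theorem}

\begin{proof}
For Theorem 2 put $S=\{\sigma\}$ and $i_\sigma=i$. For $\tau\in S$ let $\bh_\tau$ be the $\tau$-weights of $\rho$. By admissibility there are $a_1,\dots,a_r\in\frp$ whose common kernel on $\wS$ and on every $\wH^j$ is the $\frp$-eigenspace. For $S'\subset S$ let $\Pi_{S'}\subset\wS^\la$ be the subspace killed by $\frm_{\bh_\tau}$ for $\tau\in S$ and by $I_{\tau,i_\tau}$ for $\tau\in S'$. Put $X_{S'}=\Kos(a;\Pi_{S'})$. By \ref{koszul}, $X_{S'}$ is acyclic if and only if $\Pi_{S'}[\frp]=0$. We must show that $X_S$ is not acyclic.

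Fix $S'$ and $\sigma\in S\setminus S'$, and form $J$ with respect to $\sigma$. Let $I^\sigma\subset U^\sigma$ be generated by the conditions defining $\Pi_{S'}$ at the embeddings other than $\sigma$. Put
\[X_0=\RHom_{U^\sigma}\big(U^\sigma/I^\sigma,\Kos(a;\wS^\la)\big),\qquad\cY=\RHom_{U^\sigma}\big(U^\sigma/I^\sigma,\Kos(a;R\widetilde\Gamma)^\la\big).\]
Then \ref{inj}, \ref{compare}, \ref{other} and \eqref{unif} give
\begin{equation}\label{three}
X_{S'}\simeq\Kos(z;X_0),\qquad\cR(X_{S'})\simeq X_{S'\cup\{\sigma\}},\qquad J(X_0)\cong\Dif(\cY).
\end{equation}

{\it Claim: if $\rho$ occurs in the first nonzero cohomology group $H^m(\cY)$, then $X_{S'\cup\{\sigma\}}$ is not acyclic.}

Put $W_0=\Hom_{\Gal_F}(\rho,H^m(\cY))$. As $\rho$ is absolutely irreducible, $\rho\ot W_0$ is a closed subrepresentation of $H^m(\cY)$. So $\bbH^j(X_0)=0$ for $j<m$, and \eqref{embed} embeds $(D^+[1/t]/D^+)\ot W_0$ into $\bbH^m(X_0)$. For each weight $h_b$ of $\rho$ choose an eigenvector $e_b\in D^+/t$. The space $t^{-1}e_b\ot W_0$ is killed by $t$, so by \eqref{box} the element $P(h_b)$ kills $W_0$. The $n$ weights are distinct and $P$ is monic of degree $n$. Hence $\frm_{\bh_\sigma}$ kills $W_0$.

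By \eqref{three} and \ref{defJ} we have $\bbH^{m-1}(X_{S'})=0$ and $\bbH^m(X_{S'})=\bbH^m(X_0)[\frm_{\bh_\sigma}]$. Let $e$ be as in \eqref{dR} for the wall $i=i_\sigma$. Then $W=t^{-k-1}e\ot W_0$ lies in $\bbH^m(X_{S'})$ and satisfies the hypotheses of \ref{local}. So $\cR(X_{S'})$ is not acyclic, which proves the claim.

{\it Theorem 2.} Here $S'=\emptyset$ and $I^\sigma=0$. By \ref{koszul} the first nonzero cohomology group of $\cY$ is $\wH^q[\frp]^\la$. The representation $\rho$ occurs in it, because locally analytic vectors are dense in the admissible representation $\Hom_{\Gal_F}(\rho,\wH^q[\frp])$. The claim applies.

{\it Theorem 3.} We show by induction on $S'$ that $X_{S'}$ is not acyclic. For $S'=\emptyset$ this is (b). If $X_{S'}$ is not acyclic, then $J(X_{S'})\ne0$ by \ref{cons}. So $\cY\ne0$ by \eqref{three}. Let $\mathfrak a$ be the kernel of $E[\Gal_F]\to{\rm End}(\rho)$. By (a) and \ref{koszul}, $\mathfrak a$ acts nilpotently on the cohomology of $\Kos(a;R\widetilde\Gamma)$, and hence on each cohomology group of $\cY$. The first nonzero group therefore has a nonzero subspace killed by $\mathfrak a$, that is, $\rho$ occurs in it. The claim completes the induction.
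\end{proof}

\begin{thebibliography}{99}
\bibitem{AW} K. Ardakov, S. Wadsley, {\it On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).
\bibitem{BB} A. Beilinson, J. Bernstein, {\it A generalization of Casselman's submodule theorem}, Progr. Math. 40 (1983).
\bibitem{BC} L. Berger, P. Colmez, {\it Th\'eorie de Sen et vecteurs localement analytiques}, Ann. Sci. \'ENS 49 (2016).
\bibitem{BG} J. Bernstein, S. Gelfand, {\it Tensor products of finite and infinite dimensional representations of semisimple Lie algebras}, Compositio Math. 41 (1980).
\bibitem{BLR} N. Boston, H. Lenstra, K. Ribet, {\it Quotients of group rings arising from two-dimensional representations}, C. R. Acad. Sci. Paris 312 (1991).
\bibitem{BHS} C. Breuil, E. Hellmann, B. Schraen, {\it A local model for the trianguline variety and applications}, Publ. Math. IH\'ES 130 (2019).
\bibitem{Col} P. Colmez, {\it Correspondance de Langlands locale $p$-adique et changement de poids}, J. Eur. Math. Soc. 21 (2019).
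\bibitem{Ding} Y. Ding, {\it Change of weights for locally analytic representations of $\GL_2(\Qp)$}, preprint.
\bibitem{DPS} G. Dospinescu, V. Pa\v{s}k\=unas, B. Schraen, {\it Infinitesimal characters in arithmetic families}, arXiv:2012.01041.
\bibitem{DR} G. Dospinescu, J. E. Rodr\'iguez Camargo, {\it A Jacquet--Langlands functor for $p$-adic locally analytic representations}, arXiv:2411.17082.
\bibitem{Fon} J.-M. Fontaine, {\it Arithm\'etique des repr\'esentations galoisiennes $p$-adiques}, Ast\'erisque 295 (2004).
\bibitem{GH} B. Gross, M. Hopkins, {\it Equivariant vector bundles on the Lubin--Tate moduli space}, Contemp. Math. 158 (1994).
\bibitem{Hum} J. Humphreys, {\it Representations of semisimple Lie algebras in the BGG category $\cO$}, AMS, 2008.
\bibitem{JLS} A. Jena, A. Lahiri, M. Strauch, {\it Translation functors for locally analytic representations}, arXiv:2107.08493.
\bibitem{JiaI} Y. Jiang, {\it Classicality for Hilbert modular forms}, arXiv:2605.18426.
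\bibitem{JiaII} Y. Jiang, {\it Fontaine operators and Vinberg semigroups}, arXiv:2611.35340.
\bibitem{Liu} K. Liu, {\it Local-global compatibility of mod $p$ Langlands program for certain Shimura varieties}, preprint.
\bibitem{Mat} K. Matsumoto, {\it On the classicality theorem and its applications to the automorphy lifting theorem and the Breuil--M\'ezard conjecture in some $\GL_2(\mathbb Q_{p^2})$ cases}, arXiv:2512.04641.
\bibitem{PanI} L. Pan, {\it On locally analytic vectors of the completed cohomology of modular curves}, Forum Math. Pi 10 (2022).
\bibitem{PanII} L. Pan, {\it On locally analytic vectors of the completed cohomology of modular curves II}, arXiv:2209.06366.
\bibitem{QS} T. Qiu, B. Su, {\it Locally analytic vectors in the completed cohomology of unitary Shimura curves}, preprint.
\bibitem{RZ} M. Rapoport, T. Zink, {\it Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141 (1996).
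\bibitem{RR} J. Rodrigues Jacinto, J. E. Rodr\'iguez Camargo, {\it Solid locally analytic representations of $p$-adic Lie groups}, Represent. Theory 26 (2022); and its sequel {\it Solid locally analytic representations}.
\bibitem{ST} P. Schneider, J. Teitelbaum, {\it Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).
\bibitem{Sch} P. Scholze, {\it On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).
\bibitem{SW} P. Scholze, J. Weinstein, {\it Moduli of $p$-divisible groups}, Camb. J. Math. 1 (2013).
\bibitem{Su} B. Su, {\it Translations and the locally analytic ${\rm Ext}^1$-conjecture for $\GL_2(L)$}, preprint.
\bibitem{Var} Y. Varshavsky, {\it $p$-adic uniformization of unitary Shimura varieties}, Publ. Math. IH\'ES 87 (1998).
\bibitem{Wu} Z. Wu, {\it Geometric translations of $(\varphi,\Gamma)$-modules for $\GL_2(\Qp)$}, preprint.
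\end{thebibliography}

\end{document}
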